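# Unitaries of determinant zero are single commutators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a unital, separable, simple, pure C\*-algebra whose quasitraces are traces. We prove that every non-scalar unitary in the kernel of the de la Harpe–Skandalis determinant is a single commutator of two unitaries in that kernel. So the simple group attached to $A$ satisfies the analogue of Ore's conjecture. The theorem covers all unital classifiable C\*-algebras, including the projectionless Jiang–Su algebra, and the reduced C\*-algebras of nonabelian free groups.

## 1. Introduction

Write $(x,y)=xyx^{-1}y^{-1}$. For a unital C\*-algebra $A$, let $U^0(A)$ be the identity component of the unitary group and $T(A)$ the set of tracial states. The de la Harpe–Skandalis determinant [HS1] is the homomorphism
$$\Delta:U^0(A)\to \operatorname{Aff}T(A)/\{\tau\mapsto\tau(x):x\in K_0(A)\}$$
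sending $e^{2\pi ih}$ to the class of $\tau\mapsto\tau(h)$. Put $SU(A)=\ker\Delta$. This group contains all commutators of $U^0(A)$. The basic problem is whether the determinant is the only obstruction to being a commutator.

In $SU(n)$ every element is a commutator [Go]. The same holds in every finite nonabelian simple group, as Ore conjectured [LOST].

**Previous results.** For C\*-algebras, the known theorems give products of commutators.

- De la Harpe and Skandalis [HS2] treated simple AF algebras and infinite simple algebras. Thomsen [Th] and Ng [Ng] treated further classes with many projections.
- Ng and Robert [NR1] treated separable, simple, pure algebras of stable rank one whose quasitraces are traces. Here *pure* means that the Cuntz semigroup is almost unperforated and almost divisible. They showed that an element of $SU(A)$ which is a product of $k$ exponentials is a product of $7k+29$ commutators. This bound is uniform only when the exponential rank is known to be finite. See [NR2, Ro] for non-simple algebras.
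- For simple unital $A$, the commutator subgroup of $U^0(A)$ is simple modulo its centre; see [Ro, CR].
- Very recently, every unitary in a $\mathrm{II}_1$ factor was shown to be a single commutator [P1]. There are also recent single-commutator theorems for the additive problem in C\*-algebras of real rank zero [P2].

I know of no earlier single-commutator theorem for $SU(A)$ even when $A$ is a UHF algebra.

**Results.** Throughout, **$A$ is a unital, separable, simple, pure C\*-algebra whose 2-quasitracial states are traces.** By Thiel's theorem [Thi], this includes every unital, separable, simple, infinite-dimensional C\*-algebra with strict comparison by traces.

**Theorem A.** *Every non-scalar $u\in SU(A)$ equals $(v,w)$ for some $v,w\in SU(A)$. In particular, every element of the simple group $SU(A)/\text{centre}$ is a commutator.*

**Theorem B.** *A scalar $\lambda1\in SU(A)$ is a commutator in $U^0(A)$ in each of the following cases: $A$ is nuclear; $A$ is purely infinite; traces separate $K_0(A)$; $\lambda$ is not a root of unity. In the first three cases, therefore,*
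$$\ker\Delta=\{(v,w):v,w\in U^0(A)\}.$$

This equality holds for UHF algebras, irrational rotation algebras, Cuntz algebras and the Jiang–Su algebra. It also holds for $C_r^*(\mathbb F_n)$, $2\le n\le\infty$, which has strict comparison [AGKP] and $K_0=\mathbb Z[1]$.

For the roots of unity not covered by Theorem B, we obtain only a product of two commutators. We do not treat the single-commutator problem for invertible elements or non-unital algebras.

**Method.** We solve
$$uw=v\,w\,c\,v^* \tag{1}$$
exactly, with a defect $c$ in a small hereditary subalgebra. At the same time, $v$ and $w$ are required to act as prescribed permutations on certain copies of that subalgebra. Sections 4 and 5 solve (1) for a perturbation of $u$. Section 6 shows that the linearized equation is solvable with a bound independent of the perturbation, so the error can be removed. Section 3 shows that $c$ is a product of 78 commutators. Finally, the prescribed permutations encode a genus 78 cover of the punctured torus, and its handles absorb these commutators.

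The covering argument is an idea of Culler [Cul]. The use of the trace-kernel ideal follows Matui and Sato [MS]; compare [EHSSTW]. The gradual rotation in Section 5 is in the spirit of Berg's technique [Be].

## 2. Preliminaries

For a hereditary subalgebra $K\subseteq A$, put $U(K)=U(A)\cap(1+K)$, with identity component $U^0(K)$. For an abstract C\*-algebra we use the same notation in its unitization. An element $x\in A$ *acts on* a subalgebra $H$ *as* a multiplier $T$ if $xh=Th$ and $hx=hT$ for all $h\in H$. Write $\operatorname{her}(a)=\overline{aAa}$ and $d_\tau(a)=\lim_n\tau(a^{1/n})$.

Either $A$ is purely infinite, or $T(A)\ne\emptyset$ and $A$ has stable rank one [L2]. We call the latter the *finite case*. In the finite case we use the following facts.

- **(F1)** If $a,b\in(A\otimes\mathbb K)_+$ and $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(A)$, then $a=x^*x$ with $xx^*\in\operatorname{her}(b)$. This is strict comparison combined with [CEI, Theorem 3].
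- **(F2)** Every strictly positive continuous affine function on $T(A)$ has the form $\tau\mapsto d_\tau(a)$ with $a\in(A\otimes\mathbb K)_+$; see [NR1, §4].
- **(F3)** Let $J=\{(a_k)\in\ell^\infty(A):\sup_\tau\tau(a_k^*a_k)\to0\}$. Then $Q=\ell^\infty(A)/J$ has real rank zero [FL, Fu].

We also use two facts that do not require finiteness.

- **(F4)** $U(K)\cap U^0(A)=U^0(K)$ for hereditary $K\subseteq A$. Indeed, if $K\neq0$ then $K_1(K)\cong K_1(A)$, and $K$ is $K_1$-injective [Ri, Cun].
- **(F5)** In a unital C\*-algebra of real rank zero, the unitaries with finite spectrum are dense in $U^0$ [L1].

**Lemma 2.1** (Graves [Gr]). *Let $\Psi$ be a $C^2$ map from the ball of radius $r_0$ in a Banach space to a Banach space $Y$, with $\Psi(0)=0$ and $\|\Psi''\|\le C_0$. Suppose that each $y\in Y$ equals $\Psi'(0)x$ for some $x$ with $\|x\|\le C\|y\|$. Then the image of $\Psi$ contains a ball about $0$ whose radius depends only on $r_0,C_0,C$.*

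**Lemma 2.2.** *Given $M\ge2$ and $\delta>0$, there is $N$ with the following property. If $\lambda,\mu\in\mathbb T$ and $|\lambda-\mu|\ge\delta$, then every $T\in U(M)$ with $\det T=(\lambda\mu^{M-1})^N$ is a product of $N$ matrices $\lambda P+\mu(1-P)$, where each $P$ is a rank-one projection.*

*Proof.* Choose rank-one projections $P_1,\dots,P_r$ generating $M_M$. Put $d_l=\lambda P_l+\mu(1-P_l)$ and $D=d_1\cdots d_r$. Consider the map
$$U(M)^r\to SU(M),\qquad (g_l)\mapsto\Big(\prod_l g_ld_lg_l^{-1}\Big)D^{-1}.$$
An element of $\mathfrak{su}(M)$ orthogonal to the range of its differential at the identity commutes with $d_1$, then with $d_2$, and so on. Hence it is zero, and the differential is onto.

By Lemma 2.1 and compactness in $(\lambda,\mu)$, the image contains a conjugation-invariant neighbourhood $\mathcal V$ of $1$ independent of $(\lambda,\mu)$. Choose $s$ with $\mathcal V^s=SU(M)$. Then $(\mathcal VD)^s=SU(M)D^s$, so $N=rs$ works. ∎

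Let $\sigma(j)=j+1$ and $\omega(j)=-j$ be permutations of $\mathbb Z/155$. For a group $G$, we regard the wreath product $G\wr S_{155}$ as a group of monomial matrices.

**Lemma 2.3.** *Let $\mathbf c\in G^{155}$ have one entry that is a product of $78$ commutators, and all other entries $1$. Then there are $\mathbf s,\mathbf t\in G^{155}$ with*
$$(\sigma\mathbf s,\omega\mathbf t)=\mathbf c\,(\sigma,\omega).$$

*Proof.* Let $c$ be the distinguished entry, in position $j_0$. The fundamental group $F=\langle s,t\rangle$ of the punctured torus acts on $\mathbb Z/155$ through $\sigma,\omega$. The boundary word $\partial=(s,t)$ acts as $\sigma^2$, which is a single cycle.

So the associated cover is connected, has one boundary component, and has Euler characteristic $-155$. Its genus is $78$. The stabilizer $F_0$ of $j_0$ therefore has a free basis $x_1,y_1,\dots,x_{78},y_{78}$ with $\partial^{155}=\prod_i(x_i,y_i)$.

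Choose a homomorphism $F_0\to G$ sending $\partial^{155}$ to $c$. Induce it to $F$ using the coset representatives $1,\partial,\dots,\partial^{154}$. The resulting homomorphism $F\to G\wr S_{155}$ lifts the permutation action and sends $\partial$ to $\mathbf c(\sigma,\omega)$. ∎

## 3. A uniform bound

**Proposition 3.1.** *In the finite case, let $K\subseteq A$ be a nonzero hereditary subalgebra. Every $c\in U^0(K)$ is a product of seven exponentials $e^{ih}$ with $h\in K_{sa}$.*

*Proof.* Put $J_K=J\cap\ell^\infty(K)$ and $Q_K=\ell^\infty(K)/J_K$. The algebra $Q_K$ is hereditary in $Q$, so it has real rank zero. Regard $c$ as a constant sequence. By (F5), its image in $U^0(Q_K)$ is a product of two exponentials. Lifting them gives $c=e^{ih}e^{ih'}c_1$ with $c_1\in U(J_K)$.

The class of $c_1$ vanishes in $K_1(\ell^\infty(K))$. So its class in $K_1(J_K)$ is the image of some $x\in K_0(Q_K)$ under the exponential map.

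We may write $x=\sum n_i[p_i]$ with $n_i\in\mathbb Z$ and pairwise orthogonal projections $p_i\in Q_K$. Indeed, $x$ is a difference of classes of projections in matrices over a unital corner $pQ_Kp$. By Riesz decomposition [Zh], each of these classes is a sum of classes of subprojections of $p$. Using Riesz decomposition repeatedly, we refine a partition of $p$ until each of those subprojections is equivalent to a sum of its members.

Lift the $p_i$ to orthogonal positive contractions $a_i$. With $a=\pm2\pi\sum n_ia_i$ and the appropriate sign, $c_2=e^{-ia}c_1$ is trivial in $K_1(J_K)$. The algebra $\ell^\infty(A)$ has stable rank one, and hence so does its hereditary subalgebra $J_K$. Therefore
$$c_2=e^{ih_1}\cdots e^{ih_N}$$
for some $N$ and some self-adjoint $h_j\in J_K$.

Put $s=\sum h_j^2$. Replace each $h_j$ by $f(s)h_jf(s)$, where $0\le f\le1$ vanishes on $[0,2\delta]$ and equals $1$ on $[3\delta,\infty)$. For small $\delta$, this changes the product by less than $1/2$. There is a positive contraction $s'$, given by a function of $s$ vanishing on $[0,\delta]$, which acts as a unit on the new $h_j$. Its coordinates satisfy $d_\tau(s'_k)\le\tau(s_k)/\delta\to0$ uniformly in $\tau$.

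Now evaluate everything at one large coordinate $k$. By (F1), $K$ contains a hereditary copy of $M_N(D)$, where $D=\operatorname{her}(s'_k)$. The isomorphism of $D$ onto the last corner is implemented by the polar part of an element of $K$. By stable rank one, it is a pointwise limit of unitary conjugations in $K$.

So, up to conjugation and a total error less than $1$, the $k$th coordinate of $c_2$ is
$$V=\operatorname{diag}(1,\dots,1,g_1\cdots g_N),\qquad g_j=e^{ih_{j,k}}.$$
The error costs one exponential.

Put $W=\operatorname{diag}(1,g_1,g_1g_2,\dots,g_1\cdots g_{N-1})$ and $S=\exp(iL\otimes s_k')$, where $e^{iL}\in M_N$ is the cyclic shift. Then
$$V=\big(W\operatorname{diag}(g_1,\dots,g_N)W^*\big)\,(WS^*W^*)\,S$$
is a product of three exponentials. The total is $2+1+1+3=7$. ∎

**Proposition 3.2.** *Let $K\subseteq A$ be a nonzero hereditary subalgebra, assumed unital if $A$ is purely infinite. Every $c\in U(K)\cap SU(A)$ is a product of $78$ commutators in $U^0(K)$.*

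*Proof.* By (F4), $c\in U^0(K)$.

*Finite case.* The algebra $K$ is separable, simple and pure, it has stable rank one, and its bounded quasitraces are traces. Every bounded trace on $K$ extends to a bounded trace on the unital algebra $A$, and $K_0(K)\cong K_0(A)$. So $c$ has determinant zero in $K$.

By [NR1, Theorem 1.1], which holds without a unit, a product of $k$ exponentials in $K$ with determinant zero is a product of $7k+29$ commutators in $U^0(K)$. Take $k=7$. (Any universal bound would serve equally well below.)

*Purely infinite case.* Since $K$ has real rank zero, $c$ is a product of two exponentials by (F5). Every self-adjoint element of $K$ is a sum of two commuting self-adjoint elements, each annihilated by a nonzero projection of $K$. For a non-scalar element, use a partition of unity on its spectrum. For a scalar, use a nontrivial projection. So it suffices to write $e^{ih}$ as a product of two commutators when $h=php$ for a projection $p\ne1_K$.

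Choose a projection $p'$ with $p<p'<1_K$. Choose partial isometries $s_1,s_2$ with initial projection $p'$ and orthogonal ranges under $p'-p$. They extend to unitaries $t_1,t_2\in U^0(K)$ by [Cun]. Put $\phi(x)=s_1xs_1^*+s_2xs_2^*$ and $a=\sum_{j\ge0}2^{-j}\phi^j(h)$.

Then $a=h+\phi(a)/2$ is an orthogonal sum. So $x=e^{ia/2}$ satisfies $x^2=e^{ih}\,t_1xt_1^*\,t_2xt_2^*$, and
$$e^{ih}=x(x,t_2)x^{-1}\cdot(x,t_1).\qquad∎$$

## 4. Towers

**Proposition 4.1.** *Let $u\in U^0(A)$, and let $I,I'\subset\mathbb T$ be disjoint closed arcs whose interiors meet the spectrum of $u$. There is $\gamma\in(0,1/3]$ with the following property.*

*Let $L=L_0+L_1+L_2$ be a sum of positive integers with $L_1,L_2\le\gamma L$, and let $\varepsilon>0$. Then there exist*

- *a unitary $u'\in A$ with $\|u-u'\|<\varepsilon$,*
- *a nonzero hereditary subalgebra $H=M_L\otimes B\subseteq A$, and a strictly positive $b\in B$ of norm one,*
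- *finitely many orthogonal multiplier projections $q_\alpha$ of $B$, with sum $1$, commuting with $b$, and indexed by triples $\alpha=(z,\lambda,\mu)\in\mathbb T\times I\times I'$,*

*such that, with $e=1_L\otimes b$ and $B^\circ=\{x\in B:bx=xb=x\}$:*

**(T1)** *$u'$ acts on $H$ as $\sum_\alpha\operatorname{diag}(z1_{L_0},\lambda1_{L_1},\mu1_{L_2})\otimes q_\alpha$.*

**(T2)** *$1-e=x^*x$ for some $x\in A$ with $xx^*\in e_{11}\otimes B^\circ$.*

*Proof.* Suppose first that $A$ is purely infinite. Choose spectral points $\lambda\in I$ and $\mu\in I'$. By functional calculus, there is $u'$ close to $u$ which acts as $\lambda$ on one nonzero projection and as $\mu$ on another. Place $L_0+L_1$ orthogonal copies of $1_A$ under the first projection and $L_2$ copies under the second. Take $b=1_B$ and the single triple $(\lambda,\lambda,\mu)$.

Now consider the finite case. Choose continuous $h,h':\mathbb T\to[0,1]$, supported in $I$ and $I'$ respectively, with $h(u),h'(u)\ne0$. Choose $\gamma>0$ with $\tau(h(u)),\tau(h'(u))\ge3\gamma$ for all $\tau$.

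*Step 1: approximate eigenspaces.* Fix a small $\delta<\min(\varepsilon,1)/12$. By (F3) and (F5), the image $\bar u$ of $u$ in $Q$ is within $\delta$ of a unitary $\sum_{z\in Z}zp_z$ with finite spectrum $Z$. If $\delta$ is small enough, then
$$\sum_{z\in I}p_z\ge h(\bar u)-\gamma,\qquad\sum_{z\in I'}p_z\ge h'(\bar u)-\gamma.$$

Lift the $p_z$ to orthogonal positive contractions $a_z\in\ell^\infty(A)$. Write $u-\sum za_z=r+j$ with $\|r\|\le\delta$ and $j\in J$; then $\|j\|\le3$. Put $\eta=\delta/(5|Z|)$ and
$$c_z=\eta^{-2}\big(a_z(1-j^*j-jj^*)a_z-1+\eta^2\big)_+ .$$
These are again orthogonal positive contractions lifting the $p_z$. Evaluate at a sufficiently large coordinate, and discard any $c_z$ that is zero there. The strictly positive functions $\rho_z(\tau)=\tau(c_z)$ then satisfy
$$1-\tfrac1{4L}<\sum_z\rho_z\le1,\qquad\sum_{z\in I}\rho_z>\gamma,\qquad\sum_{z\in I'}\rho_z>\gamma .$$

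Let $P_z\in A^{**}$ be the support projection of $c_z$. A unit vector $\xi$ in its range satisfies
$$\|a_z\xi\|^2-\|ja_z\xi\|^2-\|j^*a_z\xi\|^2\ge1-\eta^2 .$$
Hence $\|\xi-a_z\xi\|\le\eta$ and $\|j\xi\|,\|j^*\xi\|\le4\eta$. With $P=\sum P_z$ and $u_0=\sum zP_z$, we obtain
$$\|uP-u_0\|,\ \|Pu-u_0\|\le\delta+5\eta|Z|=2\delta. \tag{2}$$

*Step 2: matching ranks.* Since $T(A)$ is a Choquet simplex, $\operatorname{Aff}T(A)$ with the strict order has Riesz decomposition and refinement. Put $\kappa=L^{-1}\sum\rho_z$.

Since $L_1\kappa,L_2\kappa\le\gamma$, we can write $\rho_z=\rho_z^0+\rho_z^1+\rho_z^2$ with nonnegative summands and $\sum_z\rho^i_z=L_i\kappa$. We can also require $\rho_z^1=0$ for $z\notin I$ and $\rho_z^2=0$ for $z\notin I'$. Take a common refinement $\kappa=\sum_\alpha\kappa_\alpha$ of the three decompositions $\kappa=\sum_z\rho_z^i/L_i$, and discard zero terms. It is indexed by triples $\alpha=(z,\lambda,\mu)$.

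By (F2), choose positive contractions $b_\alpha$ with rank functions $(1-\frac1{4L})\kappa_\alpha$. Put $\tilde b=\bigoplus b_\alpha$, and let $q_\alpha$ be the corresponding multiplier projections of $\tilde B=\operatorname{her}(\tilde b)$. Among the $L$ copies of $b_\alpha$ in $1_L\otimes\tilde b$, label $L_0$ by $z$, $L_1$ by $\lambda$, and $L_2$ by $\mu$.

The copies with a given label $z\in Z$ have total rank $(1-\frac1{4L})\rho_z<d_\tau(c_z)$. By (F1), their direct sum embeds in $\operatorname{her}(c_z)$. Together these embeddings identify $M_L\otimes\tilde B$ with a hereditary subalgebra of $A$, on which $u_0$ acts as in (T1).

*Step 3: cutting down.* We have $d_\tau(1_L\otimes\tilde b)>1-\frac1{2L}$ for all $\tau$. By compactness, there is a continuous $0\le f_0\le1$, vanishing near $0$, with $\tau(1_L\otimes f_0(\tilde b))>1-\frac1{2L}$ for all $\tau$. Choose continuous $0\le f_1,f_2\le1$, vanishing near $0$, with $f_1f_0=f_0$ and $f_2f_1=f_1$.

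Put $b=f_1(\tilde b)$ and $B=\operatorname{her}(b)$. Then
$$d_\tau(1-e)<\tfrac1{2L}<d_\tau(e_{11}\otimes f_0(\tilde b)),$$
so (F1) gives (T2).

Finally, put $e_2=1_L\otimes f_2(\tilde b)$ and
$$y=(1-e_2)u(1-e_2)+u_0(2e_2-e_2^2)\in A.$$
By (2), $\|y-u\|\le6\delta$. Also $y$ acts on $H$ as the unitary multiplier $u_0$. So $u'=y|y|^{-1}$ satisfies (T1), and $\|u'-u\|\le12\delta<\varepsilon$. ∎

## 5. Solving the equation for a perturbation of $u$

### 5.1. The data

Fix a non-scalar $u\in SU(A)$, and choose $I,I',\gamma$ as in Proposition 4.1. Put $\Omega=\mathbb Z/155\sqcup\{*\}$. Index the rows of $M_M$, where $M=158$, by $\Omega\sqcup\{\mathrm{in},\mathrm{out}\}$. Extend $\sigma$ and $\omega$ by fixing the three new indices.

Fix rank-one projections $P_1,\dots,P_r$ generating $M_M$. Take $N$ from Lemma 2.2 with $\delta=\operatorname{dist}(I,I')$. Fix an integer $k\ge\max(r+2N+1,\,3/\gamma)$, and put $n=k^2+1$.

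For a triple $(z,\lambda,\mu)\in\mathbb T\times I\times I'$, define $u_1,\dots,u_n\in U(M)$ as follows.

1. Put $u_j=\mu1$ for $1\le j\le k$, and $u_j=\lambda1$ for $j=k+1,2k+1,\dots,k^2+1$.
2. The $r+2N$ matrices immediately after $u_{k+1}$ have the form $\lambda P+\mu(1-P)$, with $P$ of rank one.
3. All remaining $u_j$ equal $z1$.

In item 2, the first $r$ projections are $P_1,\dots,P_r$. We call the last $N$ of these matrices the *cyclic block*. By Lemma 2.2, choose them so that their product $R$ is a scalar multiple of the matrix of a fixed $M$-cycle. By the same lemma, choose the middle $N$ matrices so that
$$U:=u_1\cdots u_n=(\sigma,\omega)\operatorname{diag}(1,\dots,1,\zeta). \tag{3}$$
Here $\zeta\in\mathbb T$ is in position $\mathrm{out}$, and its value is forced by the determinant.

The numbers $L_0,L_1,L_2$ of eigenvalues labelled $z,\lambda,\mu$ do not depend on the triple. They satisfy $L_1,L_2\le3kM\le\gamma nM$.

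Let $\varepsilon\in(0,1)$, to be chosen in Section 7, and apply Proposition 4.1. Put $\mathcal Q=\operatorname{span}\{q_\alpha\}$. After changing the identification of $H$ by a unitary in $M_{nM}\otimes\mathcal Q$, we have
$$H=M_n\otimes M_M\otimes B,\qquad u'\text{ acts on }H\text{ as }u_0=\operatorname{diag}(u_1,\dots,u_n).$$
Now $u_j,R,U\in M_M\otimes\mathcal Q$ and $\zeta\in\mathcal Q$. We call the indices of $M_n$ *levels*.

For $0<t<1$ put
$$B_t=\operatorname{her}((b-t)_+),\qquad H_t=M_n\otimes M_M\otimes B_t=\operatorname{her}((e-t)_+).$$
Every unitary commuting with $e$ acts on $H_t$ as a multiplier. Put $B'=B_{2/5}$, $H'=H_{2/5}$ and $G=U^0(B')$.

Write $E_{j,p}(x)=e_{jj}\otimes e_{pp}\otimes x$. For unitaries $x$ over $B$ and $X$ over $M_M\otimes B$, write
$$[x]_{j,p}=1+E_{j,p}(x-1),\qquad[X]_j=1+e_{jj}\otimes(X-1).$$

A continuous function $F:[0,1]\to M_{nM}\otimes\mathcal Q$ with $F(0)$ scalar defines an element of $\mathbb C1+H\subseteq A$, by functional calculus in $b$. This assignment is a unital \*-homomorphism. We use the same letter for the function and the element.

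### 5.2. A first solution

Let $S\in M_{nM}$ map level $j$ identically to level $j+1$ for $j<n$, and map level $n$ to level $1$ by $\sigma$. Put $W=\operatorname{diag}(W_j)$, where $W_j=u_{j+1}\cdots u_n\,\omega$ and $W_n=\omega$. Comparing levels and using (3) gives
$$W^*S^*u_0WS=[\omega^{-1}\sigma^{-1}U\omega\sigma]_n=[\zeta]_{n,\mathrm{out}}. \tag{4}$$

Choose unitary-valued functions $v_0,w_0$ which equal $1$ at $t=0$, and equal $S,W$ respectively on $[\frac15,1]$. Choose a unitary-valued function $\beta$ with $\beta=w_0$ on $[0,\frac45]$ and $\beta(1)=1$. All three define elements of $U^0(A)$, since cones are contractible.

Define continuous functions, linear on the omitted intervals, by

- $\theta=\pi/2$ on $[0,\frac15]$ and $\theta=0$ on $[\frac25,1]$;
- $g=0$ on $[0,\frac25]$ and $g=1$ on $[\frac35,1]$;
- $\psi=\pi/2$ on $[0,\frac35]$ and $\psi=0$ on $[\frac45,1]$.

Let $\Theta(t)$ be the diagonal matrix with $\psi(t)$ in position $(n,\mathrm{out})$ and $\theta(t)$ elsewhere. It is scalar for $t\le\frac15$, and it commutes with $W$. Hence
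$$\Theta w_0=w_0\Theta=\Theta\beta=\beta\Theta. \tag{5}$$
Both $\Theta$ and $\beta-1$ lie in $\mathcal J:=\operatorname{her}(1-e)$.

Write $\zeta=e^{i\varphi}$ with $\varphi\in\mathcal Q_{sa}$. Put
$$x_0=e^{i\varphi g(b)}\in G,\qquad d_0=w_0^*v_0^*u'w_0v_0,\qquad d=d_0[x_0]_{n,\mathrm{out}}^{-1}.$$
By (4), $d_0$ multiplies functions vanishing on $[0,\frac15]$, on either side, as $[\zeta]_{n,\mathrm{out}}$ does. The function $\cos\Theta$ vanishes on $[0,\frac15]$, and $g=1$ wherever $\cos\psi\ne0$. Therefore
$$(d-1)\cos\Theta=\cos\Theta\,(d-1)=0. \tag{6}$$
Thus $\sin\Theta$ acts as a unit on $d-1$, and $d-1\in\mathcal J$. By (F4), $d,\beta\in U^0(\mathcal J)$.

### 5.3. A rotation

By (T2) and polar decomposition, there is a partial isometry $\iota\in A^{**}$ whose initial projection is the support of $1-e$, such that $\iota\mathcal J\subseteq A$ and
$$\iota x\iota^*=E_{n,\mathrm{in}}(\rho(x))\qquad(x\in\mathcal J).$$
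Here $\rho:\mathcal J\to B^\circ$ is a \*-homomorphism, which we extend to unitizations. The initial and final projections of $\iota$ are orthogonal.

Put
$$\xi=\iota\Theta,\qquad y=\exp(\xi-\xi^*),\qquad v=v_0y\in U^0(A).$$
The exponential series gives
$$y^{\pm1}\eta=(\cos\Theta)\eta\pm\iota(\sin\Theta)\eta\qquad\text{whenever }\iota^*\eta=0. \tag{7}$$
The last term lies in $\overline{H'A}$. By (6) and (7), $y^*(d-1)y=\iota(d-1)\iota^*$. That is,
$$y\,[\rho(d)]_{n,\mathrm{in}}\,y^*=d. \tag{8}$$

### 5.4. Collecting the defect

Let $X\in G^M$ be a diagonal matrix. Let $\hat X$ be the product of the $[X]_j$ over the levels $j$ of the cyclic block. Put $\hat u=\hat Xu'\hat X^*$. It acts on $H$ as a diagonal multiplier $\operatorname{diag}(\hat u_j)$.

Define $\hat U,\hat W$ from the $\hat u_j$ as $U,W$ were defined from the $u_j$. The unitary $W^*\hat W$ is trivial on level $n$. It lies in $U^0(H')$, as one sees by deforming $X$ to $1$. Put $w_1=w_0(W^*\hat W)$. Then
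$$w_1^*v_0^*\hat uw_1v_0=d_0[Y]_n,\qquad\text{where } Y=(\omega\sigma)^{-1}U^{-1}\hat U\,\omega\sigma. \tag{9}$$
Indeed, the two sides differ by an element of $H'$, and by the computation in (4) they act on $H'$ as the same multiplier.

Let $\Lambda\in1\otimes\mathcal Q$ be the product of the $u_j$ after the cyclic block. Then
$$U^{-1}\hat U=\Lambda^{-1}(R^{-1}XRX^{-1})\Lambda .$$
List the indices along the cycle of $R$. The matrix $R^{-1}XRX^{-1}$ is diagonal, with entries $\delta^{-1}X_{p+1}\delta\,X_p^{-1}$ for a unitary $\delta\in\mathcal Q$. Unitaries of $\mathcal Q$ normalize $G$. So $Y\in G^M$, and by choosing the $X_p$ recursively we may prescribe any $M-1$ entries of $Y$.

Put $z=\rho(\beta)\rho(d)\in G$, and choose $X$ so that
$$Y_{\mathrm{out}}=x_0^{-1},\qquad Y_{\mathrm{in}}=\rho(\beta)z^{-1},\qquad Y_p=1\quad(p\in\Omega\setminus\{0\}).$$
Call the remaining entry $c=Y_0$. Define
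$$Z=\prod_{j=1}^n[z]_{j,\mathrm{in}},\qquad w=w_1Z\in U^0(A),\qquad K_0=e_{nn}\otimes M_\Omega\otimes B'.$$

**Proposition 5.1.** *We have*
$$\hat uw=v\,w\,[c]_{n,0}\,v^*.$$
*Moreover, $v$ acts as $S$ on $M_n\otimes M_\Omega\otimes B'$, and $w$ acts as $\omega$ on $K_0$.*

*Proof.* The elements $\xi$, $\xi^*$ and $Z-1$ annihilate $M_n\otimes M_\Omega\otimes B'$. This proves the last sentence, and it shows that $[c]_{n,0}$ commutes with $y$ and $Z$.

Put $w_2=w_1[Y_{\mathrm{in}}]_{n,\mathrm{in}}Z$, so that $w=w_2[\rho(d)]_{n,\mathrm{in}}$. The unitary $Z$ commutes with $v_0$. The unitary $d$ commutes with $Z$ and $[Y_{\mathrm{in}}]_{n,\mathrm{in}}$, because $\mathcal J$ is orthogonal to $M_{nM}\otimes B^\circ$. So (9) gives
$$\hat uw=v_0\,w_1d_0[Y]_nZ\,v_0^*=v_0\,w_2\,d\,[c]_{n,0}\,v_0^*. \tag{10}$$

On $E_{n,\mathrm{in}}(B')$, the unitary $w_2$ acts as $\rho(\beta)$. Hence $w_2\xi=\iota\beta\Theta$. On the other hand, $\Theta$ annihilates $W^*\hat W-1$ and $M_{nM}\otimes B^\circ$, so (5) gives $\xi w_2=\iota\beta\Theta$. Thus $w_2$ commutes with $y$.

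By (8), $ywy^*=w_2d$. Substituting this in (10) proves the proposition. ∎

## 6. The linearized equation

Put $K_1=E_{n,0}(B')$ and $F=\{a\in A:aK_0=K_0a=0\}$. Define
$$\mathcal L:A\oplus F\oplus K_1\to A,\qquad\mathcal L(a,a',h)=(a-\hat ua\hat u^*)+(va'v^*-a')+vhv^* .$$
Let $\nu(x)\in[0,\infty]$ be the infimum of $\|a\|+\|a'\|+\|h\|$ over all solutions of $\mathcal L(a,a',h)=x$. Then $\nu(x^*)=\nu(x)$, and $\nu$ is countably subadditive on convergent series.

In this section a *constant* depends only on $I,I',n$ and $P_1,\dots,P_r$. In particular, it does not depend on $\varepsilon$ or on the tower.

**Proposition 6.1.** *There is a constant $C$ such that $\nu(x)\le C\|x\|$ for all $x\in A$.*

*Proof.* Fix a smooth real function $\chi$ on $\mathbb T$, equal to $1$ on $I$ and to $0$ on $I'$. Telescoping gives $\nu(\hat u^ja-a\hat u^j)\le|j|\,\|a\|$. By the Fourier expansion of $\chi$,
$$\nu(\chi(\hat u)a-a\chi(\hat u))\le\text{const}\cdot\|a\|.$$

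*Step 0: a matrix decomposition.* There is a constant $C_1\ge1$ with the following property. For any $t\in(0,1)$ and any position $(j,p)$, every $x\in H_t$ can be written as
$$x=\big(\chi(\hat u)a-a\chi(\hat u)\big)+(Sa'S^*-a')+E_{j,p}(x'). \tag{11}$$
Here $a,a'\in H_t$, the element $a'$ is supported in levels $<n$, $x'\in B_t$, and all three have norm at most $C_1\|x\|$.

To see this, consider an entry $e_{ii'}\otimes m$ with $m\in M_M\otimes B_t$. Modulo terms of the second kind, it can be moved to any position on its own non-cyclic diagonal.

Suppose $i\ne i'$. Every integer in $[1,n-1]$ is the difference of an element of $\{k+1,2k+1,\dots,k^2+1\}$ and an element of $\{1,\dots,k\}$. On these two sets of levels, $\chi(\hat u)$ acts as $1$ and $0$ respectively. So the entry can be moved to a position where it is a term of the first kind.

Suppose $i=i'$. There is a level where $\chi(\hat u)$ acts as $P_l$, so we can remove any term $P_lm'-m'P_l$. Since the $P_l$ generate $M_M$, the subspaces $\{P_lT-TP_l:T\in M_M\}$ span the traceless matrices. Thus $m$ reduces to $e_{pp}\otimes\operatorname{Tr}(m)$, which we move to level $j$.

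All these operations are fixed linear maps on the matrix factors, tensored with the identity of $B_t$. This gives the bound.

*Step 1: the estimate on $H'$.* If $a'\in H'$ is supported in levels $<n$, then $va'v^*=Sa'S^*$. Also $vK_1v^*=E_{1,1}(B')$. Apply (11) with $(j,p)=(1,1)$.

*Step 2: the estimate on a larger subalgebra.* Put $\theta_0=1/(4C_1)$. Choose $\frac15<t_1<t_2<\frac25$ with $\theta(t_1)=\theta_0$ and $\theta(t_2)=\theta_0/2$. Put $H''=H_{t_1}$.

Apply (11) to $x\in H''$ with $(j,p)=(n,\mathrm{out})$. The last term $E=E_{n,\mathrm{out}}(x')$ lies in $F$. Since $\cos\psi$ vanishes on $[0,\frac35]$, (7) shows that $vEv^*\in H'$. So Step 1 bounds $\nu(E)$.

Replacing $Sa'S^*$ by $va'v^*$ in (11) leaves the remainder $v_0(a'-ya'y^*)v_0^*$. By (7), this lies in $H''$ and has norm at most $2\theta_0\|a'\|\le\|x\|/2$. Iterating gives $\nu(x)\le\text{const}\cdot\|x\|$ on $H''$.

*Step 3: mixed terms.* Let $f$ be a function of $e$ with values in $[0,1]$, equal to $1$ on $[0,t_1]$ and to $0$ on $[t_2,1]$. Then $fH'=0$. Also $1-f=f_1+\dots+f_n$, where $f_j\in H''$ is the part in level $j$.

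On the support of $f$ we have $\theta_0/2\le\Theta\le\pi/2$, and $v_0$ commutes with $f$. So (7) gives
$$\|fv^{\pm1}\eta\|\le\kappa\|\eta\|\quad\text{for }\eta\in\overline{fA},\qquad\text{where }\kappa=\cos(\theta_0/2)<1. \tag{12}$$

Let $x=\eta f_j$ with $\eta\in\overline{fA}$. Write $x_1\equiv x_2$ if $\nu(x_1-x_2)\le\text{const}\cdot\|\eta\|$. Put $V=v$ if $j<n$, and $V=v^*$ if $j=n$. We claim that
$$x\equiv VxV^*\equiv fVxV^*\equiv V^*fVx\equiv fV^*fVx. \tag{13}$$

The second and fourth differences lie in $H''$, so Step 2 applies to them. For the second, we use $Vf_j\in\overline{H''A}$, which follows from (7). When $j=n$, note that $v_0^*f_n$ has its range in level $n-1$.

The first and third differences have the form $\pm(va'v^*-a')$.

- For $j<n$, the relevant elements $a'$ are $x$ and $v^*fvx$.
- For $j=n$, they are $v^*xv$ and $fv^*xv$.

All four lie in $F$. Indeed, $K_0$ and $vK_0$ are contained in $H'$, so $f$ annihilates both. Their ranges lie in levels $n$ and $1$ respectively, so $f_jK_0=0$ for $j<n$ and $f_nvK_0=0$. This proves (13).

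The last term of (13) is $\eta'f_j$, where $\eta'\in\overline{fA}$ and $\|\eta'\|\le\kappa\|\eta\|$ by (12). Iterating gives $\nu(\eta f_j)\le\text{const}\cdot\|\eta\|$.

*Step 4: all of $A$.* By Steps 2 and 3 and taking adjoints,
$$\nu(x-fxf)\le\text{const}\cdot\|x\|\qquad(x\in A).$$
Since $fxf\in F$, we can pass from $x$ to $fxf$, then to $vfxfv^*$, and then to $(fvf)x(fvf)^*$. The total cost in $\nu$ is at most $\text{const}\cdot\|x\|$. By (12), the last element has norm at most $\kappa^2\|x\|$. Iterating completes the proof. ∎

## 7. Proof of Theorem A

**Removing the perturbation.** For self-adjoint $a\in A$, $a'\in F$ and $h\in K_1$, put
$$\Phi(a,a',h)=e^{ia}\,v\,e^{ia'}e^{ih}\,v^*\,\hat u\,e^{-ia'}e^{-ia}.$$
The map $\Psi=-i\log(\Phi\,\hat u^*)$ takes values in $A_{sa}$. It is defined on a ball of universal radius, with a universal bound on $\Psi''$. Its derivative at $0$ is
$$\Psi'(0)(a,a',h)=\mathcal L(a+a',a',h).$$

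The map $\mathcal L$ preserves adjoints. So Proposition 6.1 and Lemma 2.1 give $\varepsilon_0>0$, depending only on $C$, such that every unitary within $\varepsilon_0$ of $\hat u$ is a value of $\Phi$. Since $C$ does not depend on $\varepsilon$, we may take $\varepsilon<\varepsilon_0$ in Section 5.1. Then
$$\hat Xu\hat X^*=\Phi(a,a',h)$$
for some $a,a',h$.

Put $\tilde u=e^{-ia}\hat Xu\hat X^*e^{ia}$ and $\tilde w=e^{ia'}w$. Since $a'\in F$, the unitary $\tilde w$ still acts as $\omega$ on $K_0$. Since $\omega(0)=0$, the unitary $w$ commutes with $h$. Proposition 5.1 now gives the exact equation
$$\tilde u\tilde w=v\,\tilde w\,[\tilde c]_{n,0}\,v^*,\qquad\text{where }[\tilde c]_{n,0}=e^{ih}[c]_{n,0}. \tag{14}$$

**Absorbing the defect.** Taking determinants in (14) gives $\Delta([\tilde c]_{n,0})=\Delta(u)=0$. The hereditary subalgebra $K_1\cong B'$ is nonzero. In the purely infinite case it is unital, because there $b=1_B$. By Proposition 3.2, $\tilde c$ is a product of $78$ commutators in $G$.

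Let $\mathbf c\in G^M$ have entry $\tilde c$ in position $0$ and entries $1$ elsewhere. Apply Lemma 2.3 to $\sigma\omega\,\mathbf c\,(\sigma\omega)^{-1}$. We obtain diagonal $\mathbf s,\mathbf t\in G^M$, trivial in positions $\mathrm{in}$ and $\mathrm{out}$, with
$$(\sigma\mathbf s,\omega\mathbf t)=\sigma\omega\,\mathbf c\,\sigma^{-1}\omega^{-1}.$$
The entries $\mathbf s_*,\mathbf t_*$ may be any commuting pair in $G$. Rearranged, the identity reads
$$\omega^{-1}\mathbf s\,\omega\,\mathbf t\,\mathbf s^{-1}=\mathbf c\,\sigma^{-1}\mathbf t\,\sigma. \tag{15}$$

Put $T=\prod_{j<n}[\mathbf t]_j$, and define
$$v^\sharp=v[\mathbf s]_n,\qquad w^\sharp=\tilde w\,T\,[\mathbf t]_n .$$
Since $v$ acts as $S$ on $M_n\otimes M_\Omega\otimes B'$, we have $v^*T[\mathbf t]_nv=T[\sigma^{-1}\mathbf t\sigma]_n$. So (14) gives
$$\tilde u\,w^\sharp=v\,\tilde w\,T\,[\mathbf c\,\sigma^{-1}\mathbf t\sigma]_n\,v^*.$$
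Since $\tilde w$ acts as $\omega$ on $K_0$, we also have
$$v^\sharp w^\sharp(v^\sharp)^*=v\,\tilde w\,T\,[\omega^{-1}\mathbf s\,\omega\,\mathbf t\,\mathbf s^{-1}]_n\,v^*.$$
By (15) the right sides agree. Hence $\tilde u=(v^\sharp,w^\sharp)$, with $v^\sharp,w^\sharp\in U^0(A)$.

**Normalizing the determinants.** Let $K\subseteq A$ be a nonzero hereditary subalgebra. By simplicity, $1=\sum x_i^*x_i$ for finitely many $x_i\in\overline{KA}$. Any $h\in A_{sa}$ has the same traces as $\sum x_ihx_i^*\in K$. So single exponentials in $K$ attain every value of $\Delta$.

Choose $\mathbf s_*$ and $\mathbf t_*$ to be exponentials in two orthogonal nonzero hereditary subalgebras of $B'$. They commute. They change $\Delta(v^\sharp)$ by $\Delta([\mathbf s_*]_{n,*})$, and $\Delta(w^\sharp)$ by $n\Delta([\mathbf t_*]_{n,*})$. The range of $\Delta$ is divisible, so we can arrange that $v^\sharp,w^\sharp\in SU(A)$.

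Finally, $u$ is conjugate to $\tilde u$ in $U^0(A)$, and $SU(A)$ is normal. This proves Theorem A. ∎

## 8. Proof of Theorem B

Let $\lambda=e^{2\pi i\vartheta}$ with $0<\vartheta<1$. The rotation algebra $A_\vartheta$ is generated by two unitaries with commutator $\lambda$. By $K_1$-injectivity of $A$, it suffices to find a unital homomorphism $A_\vartheta\to A$ that is zero on $K_1$.

The algebra $A_\vartheta$ is nuclear and satisfies the UCT. The group $K_0(A_\vartheta)\cong\mathbb Z^2$ has a basis $[1],[p]$ on which the canonical faithful trace takes the values $1,\vartheta$. In the finite case, $\Delta(\lambda1)=0$ provides $x\in K_0(A)$ with $\tau(x)=\vartheta$ for all $\tau\in T(A)$.

We use the following existence theorem [CGSTW, Theorem B and Corollary C]. Let $D$ be unital, separable and nuclear, and satisfy the UCT. Let $E$ be unital, simple, separable, nuclear and $\mathcal Z$-stable. Then any unit-preserving homomorphism $K_*(D)\to K_*(E)$, together with a compatible continuous affine map from $T(E)$ to the faithful traces of $D$, is induced by a unital embedding.

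- **$A$ is purely infinite.** Apply the existence theorem with $D=A_\vartheta$ and $E=\mathcal O_\infty$. This algebra has trivial $K_1$ and embeds unitally in $A$.

In the remaining cases we may assume that $A$ is finite.

- **$A$ is nuclear.** Then $A$ is $\mathcal Z$-stable [EHSSTW, Theorem B]. Apply the existence theorem with $[p]\mapsto x$, the zero map on $K_1$, and the constant map from $T(A)$ to the canonical trace.
- **$\vartheta$ is irrational.** Then $A_\vartheta$ embeds unitally in the AF algebra with ordered $K_0$-group $\mathbb Z+\vartheta\mathbb Z$ [PV]. By comparison and cancellation of projections, the map $1\mapsto[1]$, $\vartheta\mapsto x$ is induced by a unital embedding of this AF algebra in $A$.
- **$\vartheta=l/q$ in lowest terms, and traces separate $K_0(A)$.** Then $qx=l[1]$, so $[1]$ is divisible by $q$. Hence $M_q$ embeds unitally in $A$, and we use the clock and shift matrices. ∎

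Without any of these hypotheses, a scalar in $SU(A)$ is a product of two non-scalar elements of $SU(A)$. By Theorem A it is a product of two commutators.
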